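\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\numberwithin{equation}{section}
\newcommand\rk{\operatorname{rk}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ad{\operatorname{ad}}
\newcommand\diag{\operatorname{diag}}
\newcommand\vol{\operatorname{vol}}
\renewcommand\gg{\mathfrak{g}}
\newcommand\ga{\mathfrak{a}}
\newcommand\gk{\mathfrak{k}}
\newcommand\gp{\mathfrak{p}}
\newcommand\gu{\mathfrak{u}}
\newcommand\bbr{\mathbb{R}}
\newcommand\bbc{\mathbb{C}}
\newcommand\bs{\backslash}

\title{Discrete isometry groups\\ and homological index of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an irreducible Riemannian symmetric space of noncompact type with $\rk(M)\geq 2$. The homological index $i_h(M)$ is the least codimension of a nonzero real homology class in a noncompact quotient of $M$ with positive injectivity radius. It is at most the index $i(M)$. Berndt and Olmos classified the spaces with $\rk(M)=i(M)$. We prove that the weaker equality $\rk(M)=i_h(M)$ leads to the same list. For all but finitely many $M$ we show that a quotient with homology in codimension $\rk(M)$ retracts onto a compact totally geodesic submanifold. We also prove that $i_h(M)=i(M)$ if $\rk(M)\geq 400$.
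\end{abstract}

\maketitle

\section{Introduction}

Let $M=G/K$ be an irreducible Riemannian symmetric space of noncompact type, with $G$ the identity component of its isometry group. Onishchik's index $i(M)$ is the smallest codimension of a proper totally geodesic submanifold of $M$. Berndt and Olmos proved $\rk(M)\leq i(M)$ in \cite{BO1} and settled the equality case in \cite{BO2}. The index has since been computed for every $M$ (\cite{BO3}, \cite{BOR}), and the maximal totally geodesic submanifolds of the exceptional spaces are known (\cite{KR}). Here we show that the classification in \cite{BO2} remains true when the geometric condition on the submanifold is replaced by a purely topological one.

We call a torsion-free discrete subgroup $\Gamma$ of $G$ \emph{admissible} if $\Gamma\bs M$ is noncompact and has positive injectivity radius. The \emph{homological index} of $M$ is
\[
i_h(M)=\min\{\dim(M)-k \mid H_k(\Gamma\bs M;\bbr)\neq 0 \text{ for some admissible }\Gamma\}.
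\]
Every proper complete totally geodesic submanifold has a compact quotient by an admissible group, so $i_h(M)\leq i(M)$. Admissible groups are much more general, however. They include all subgroups of infinite index in torsion-free cocompact lattices, and they can be Zariski dense. Our main result is the following.

\begin{teo}\label{main}
Let $M$ be an irreducible Riemannian symmetric space of noncompact type with $r=\rk(M)\geq 2$. Then $\rk(M)\leq i_h(M)\leq i(M)$, and the spaces with $\rk(M)=i_h(M)$ are, up to scaling, precisely
\begin{itemize}
\item[(i)] $SL_{r+1}(\bbr)/SO_{r+1}$;
\item[(ii)] $SO^o_{r,r+k}/SO_rSO_{r+k}$, $k\geq 0$, $(r,k)\neq(2,0)$.
\end{itemize}
\end{teo}

For $r\geq2$ this contains the main theorem of \cite{BO2}, of which we use only the examples. It also shows that a closed aspherical manifold of dimension $\dim(M)-\rk(M)$ cannot map $\pi_1$-injectively into a compact quotient of $M$ unless $M$ is in this list.

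Neither the assumption on the rank nor the one on the injectivity radius can be omitted. Some compact complex hyperbolic manifolds have infinite cyclic covers, and these have homology in codimension one. So does the quotient of $M$ by a cusp group of a lattice of $\mathbb Q$-rank one.

In large rank we determine $i_h(M)$ and all groups which realize it.

\begin{teo}\label{main2}
Assume that $r=\rk(M)\geq 400$. Then $i_h(M)=i(M)$. More precisely, let $\Gamma$ be admissible with $H_{\dim(M)-d}(\Gamma\bs M;\bbr)\neq0$.
\begin{itemize}
\item[(i)] If $\Gamma$ is Zariski dense, then $d>r^2/100$.
\item[(ii)] If $d=i(M)$, then $\Gamma$ acts cocompactly on a totally geodesic submanifold of codimension $d$.
\end{itemize}
\end{teo}

In codimension $\rk(M)$ the same rigidity holds for all but finitely many spaces.

\begin{teo}\label{main3}
Let $M$ be a space in the list of Theorem \ref{main} with $r\geq32$, or a space in {\rm(ii)} with $k\geq3$. If $\Gamma$ is admissible and $H_{\dim(M)-r}(\Gamma\bs M;\bbr)\neq0$, then $\Gamma$ acts cocompactly on a totally geodesic submanifold of codimension $r$.
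\end{teo}

The closest earlier work on discrete groups concerns codimensions below the rank. Connell, McReynolds and Wang \cite{CMW2}, building on \cite{CMW1} and on work of Fr\k{a}czyk and Lowe \cite{FLo}, proved vanishing up to codimension $r/8$ (or $3r/16$ or $r/4$, according to the classical type) for Zariski dense admissible groups satisfying a growth condition. They conjecture vanishing below codimension $r$ and ask what happens in codimension $r$ (\cite[Question 1]{CMW2}). They allow local coefficients, whereas ours are constant. Vanishing of cohomology with $L^p$-coefficients below the rank is proved in \cite{BBBS}. The point of the theorems above is codimension $r$ and beyond.

The sections are arranged as follows. Section \ref{prelim} collects spectral estimates. In Section \ref{flats} we show that a class of codimension $r$ is detected by maximal flats and yields a harmonic form lying in every $L^s$, $s>1$. In Section \ref{dense} we prove a large spectral gap for Zariski dense groups. Section \ref{ex} contains the examples and treats groups which are not Zariski dense. Theorem \ref{main} is proved in Section \ref{class}, and Theorems \ref{main2} and \ref{main3} in Section \ref{appl}.

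\section{Quotients of infinite volume}\label{prelim}

From now on $n=\dim(M)$ and $r=\rk(M)\geq2$. Let $\gg=\gk\oplus\gp$ be the Cartan decomposition at $p\in M$, let $\ga\subset\gp$ be maximal abelian, and let $\Psi^+$ be the set of positive restricted roots, with multiplicities $m_\alpha$ and half-sum $\rho$. We write $-E$ for the Einstein constant of $M$. Then
\begin{equation}\label{einstein}
\sum_{\alpha\in\Psi^+}m_\alpha\alpha(H)^2=E|H|^2,\qquad \sum_{\alpha\in\Psi^+}m_\alpha|\alpha|^2=rE,\qquad \sum_{\alpha\in\Psi^+}m_\alpha=n-r .
\end{equation}
For classical root systems we scale the metric so that the roots have their usual form $\pm e_i\pm e_j$, $\pm e_i$, $\pm2e_i$ with orthonormal $e_i$.

The letter $\Gamma$ always denotes an admissible group. We put $N=\Gamma\bs M$ and $Z=\Gamma\bs G$, and regard functions on $N$ as $K$-invariant functions on $Z$. Since $N$ has infinite volume, the representation $(\pi(g)f)(z)=f(zg)$ on $L^2(Z)$ has no fixed vectors. By $\Delta$ we mean the nonnegative Laplacian, and $\lambda_0$ is the bottom of its spectrum on $L^2(N)$. Poincar\'e duality gives $H_{n-d}(N;\bbr)\cong H^d_c(N;\bbr)$.

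We use the following case of a theorem of Oh (\cite[Theorem 1.1]{Oh}).

\begin{teo}\label{oh}
Take a set of pairwise strongly orthogonal positive roots $\alpha$ such that $2\alpha$ is not a root. Let $\Theta$ be their sum if $\gg$ is complex, and half their sum otherwise. For each $\epsilon>0$ there is $C>0$ such that
\[
|\langle\pi(\exp H)f,f'\rangle|\leq Ce^{-(1-\epsilon)\Theta(H)}\|f\|\,\|f'\|
\]
for all $f,f'\in L^2(N)$ and all $H$ in the closed positive Weyl chamber.
\end{teo}

For $H\in\ga$ let $(A_Hf)(z)=\int_Kf(zk\exp H)\,dk$, and put $T=\int_\ga A_H\,dH$.

\begin{lema}\label{gap}
{\rm(i)} The operator $T$ is bounded on $L^s(N)$ for $1<s<\infty$.

{\rm(ii)} If $\Theta$ in Theorem \ref{oh} is dominant, then $\lambda_0\geq\langle\Theta,2\rho-\Theta\rangle$.
\end{lema}

\begin{proof}
Theorem \ref{oh} for the highest root shows that the norm of $A_H$ on $L^2(N)$ decays exponentially in $|H|$. As $A_H$ is a contraction on $L^1$ and $L^\infty$, interpolation gives (i).

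Let $H(g)\in\ga$ be the Iwasawa projection. The spherical function $\varphi_\Theta(g)=\int_Ke^{-\Theta(H(gk))}dk$ has Laplace eigenvalue $\langle\Theta,2\rho-\Theta\rangle$. For dominant $\Theta$, Kostant's convexity theorem gives $\varphi_\Theta(\exp H)\geq e^{-\Theta(H)}$ on the positive chamber. So $|\langle\pi(g)f,f\rangle|\leq C\varphi_{\Theta'}(g)\|f\|^2$ with $\Theta'=(1-\epsilon)\Theta$. Integration against the heat kernel of $M$ yields $\|e^{-t\Delta}\|\leq Ce^{-t\langle\Theta',2\rho-\Theta'\rangle}$ for all $t>0$. This proves (ii).
\end{proof}

\section{Integration over flats}\label{flats}

Let $\mathcal B$ be the Tits building of $M$, which has dimension $r-1$. For $x\in M$ and a chamber $\xi$ of $\mathcal B$, let $V(x,\xi)$ be the Weyl cone from $x$ to $\xi$. Corresponding points of $V(x,\xi)$ and $V(y,\xi)$ have distance at most $d(x,y)$. Let $\mathbb P_x$ be the $G_x$-invariant probability measure on the set of chambers. We have $\mathbb P_x\leq C\,\mathbb P_y$ if $d(x,y)\leq1$. We call $\xi$ \emph{divergent} if $V(x,\xi)$ maps properly to $N$. This does not depend on $x$.

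\begin{lema}\label{escape}
Almost every chamber is divergent. For compact $\Omega\subset N$, the $\mathbb P_x$-probability $P_\Omega(x)$ that the image of $V(x,\xi)$ meets $\Omega$ tends to $0$ as $x\to\infty$ in $N$.
\end{lema}

\begin{proof}
Let $f_t$ be the indicator function of the $t$-neighbourhood of $\Omega$. Since $Tf_1\in L^2$, the integral $\int_\ga f_1(z\exp H)\,dH$ is finite for almost all $z$. For these $z$ the flat through $z$ meets the preimage of $\Omega$ in a bounded set. Exhausting $N$ gives the first assertion.

If the flat meets the preimage of $\Omega$ at all, the integral is at least the volume of the unit ball of $\ga$. Hence $P_\Omega\leq C\,Tf_1$, and likewise $P_\Omega(x)\leq C\,Tf_2(y)$ for $d(x,y)\leq1$. Unit balls in $N$ have volume bounded from below, so
\[
P_\Omega(x)^2\leq C\int_{B(x,1)}(Tf_2)^2\longrightarrow0 .\qedhere
\]
\end{proof}

The next lemma is an elementary relative of the Lov\'asz local lemma.

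\begin{lema}\label{select}{\sc(Selection Lemma)}
Consider countably many independent random variables and Borel events. Assume that each event depends on at most $D$ variables, each variable occurs in at most $D$ events, and each event has probability less than $(D+1)^{-D}$. Then some choice of values avoids all events.
\end{lema}

\begin{proof}
Fix the variables one at a time. By Markov's inequality there is always a value which multiplies the conditional probability of each of the at most $D$ events concerned by at most $D+1$. When all variables of an event are fixed, its conditional probability is less than $1$, and so it is $0$.
\end{proof}

Fix an orthonormal basis $H_1,\ldots,H_r$ of $\ga$. An $r$-form $\omega$ on $N$ defines the function $\omega^\flat(z)=\omega(z_*H_1,\ldots,z_*H_r)$ on $Z$. If $\omega$ has compact support, its integral
\[
R\omega(z)=\int_\ga\omega^\flat(z\exp H)\,dH
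\]
over the flat through $z$ exists almost everywhere. By Lemma \ref{escape} and Stokes' theorem, $R(d\beta)=0$ for every compactly supported $\beta$. We now prove the converse. Random cones in buildings and random flats were used for filling problems by Gromov \cite{Gr} and by Leuzinger and Young \cite{LY}.

\begin{prop}\label{crit}{\sc(Flat Criterion)}
Let $\omega$ be a closed $d$-form on $N$ with compact support. If $d<r$, or if $d=r$ and $R\omega=0$ almost everywhere, then $[\omega]=0$ in $H^d_c(N;\bbr)$.
\end{prop}

\begin{proof}
We may assume $d\geq1$. Cover $N$ by small convex balls centred at the points of a maximal separated set. As the injectivity radius is positive, the nerve $\mathcal T$ has bounded valence. The barycentre map $\mathcal T\to N$ is a proper homotopy equivalence which is smooth on simplices, and we may assume that their images have diameter at most $1$. We order the vertices of $\mathcal T$ and lift everything to $M$. It suffices to find a $\Gamma$-invariant primitive of the cochain $\sigma\mapsto\int_\sigma\omega$ with finite support modulo $\Gamma$.

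\emph{Step 1: coning in $\mathcal B$.} Let $C$ and $-C$ be opposite chambers of the Coxeter complex. For a proper face $\beta$ of $-C$, possibly empty, the convex hull of $C\cup\beta$ lies in a half-apartment and is contractible. By induction we find chains $h(\beta)$ in these hulls with $\partial h(\beta)=\beta-h(\partial\beta)$ in the augmented chain complex. The chain $(-C)-h(\partial(-C))$ is a cycle, hence a multiple of the fundamental class.

If $\eta$ is a chamber of $\mathcal B$ and $\beta$ is a proper face of a chamber $\xi$ opposite to $\eta$, we transport $h$ to the apartment spanned by $\eta$ and $\xi$. The resulting chain $h_\eta(\beta)$ lies in the convex hull of $\eta\cup\beta$ and so does not depend on $\xi$.

\emph{Step 2: a random chain map.} For each $\Gamma$-orbit of simplices $\tau$ with $\dim\tau\leq r$ choose independently a chamber $\eta_\tau$ with law $\mathbb P_{x_\tau}$, where $x_\tau$ is the first vertex of $\tau$. Extend the choice equivariantly and put
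\[
b(\emptyset)=\emptyset,\qquad b(\tau)=h_{\eta_\tau}(b(\partial\tau))\quad(\dim\tau\leq r-1).
\]
Then $\partial b=b\partial$. If $\dim\tau=r$, the cycle $b(\partial\tau)$ equals $b(\partial\tau)-h_{\eta_\tau}(\partial b(\partial\tau))$, so it is a linear combination of apartments containing $\eta_\tau$.

To control $b$ we define lists $\mathcal C(\tau)$ of chambers, of bounded length. For a vertex the list consists of $\eta_\tau$. In general it consists of all chambers of the apartments spanned by $\eta_\tau$ and an entry of $\mathcal C(\tau')$, where $\tau'$ is a facet of $\tau$. These chambers carry $b$ on all faces of $\tau$. Inductively, each of the apartments is spanned by two independent chambers with absolutely continuous laws. So it exists almost surely and has an absolutely continuous law.

Each entry of $\mathcal C(\tau)$ is a $G$-equivariant function of the $\eta_{\tau'}$ with $\tau'\subset\tau$. If all of these had the law $\mathbb P_{x_\tau}$, then so would the entry. Its actual law is therefore at most $C\,\mathbb P_{x_\tau}$, with $C$ independent of $\tau$.

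Let $\mathcal E_\tau$ be the event that the image of $V(x_\tau,\xi)$ comes within distance $1$ of the support of $\omega$ for some $\xi\in\mathcal C(\tau)$. By Lemma \ref{escape} its probability tends to $0$ as $\tau\to\infty$ in $\mathcal T$. Let $\mathcal E'_\tau$ be the null event that $\mathcal C(\tau)$ is undefined, or contains a chamber which is not divergent, or (if $d=r$) that $\omega$ has nonzero integral over the flat of one of the apartments above. Since $\mathcal T$ has bounded valence, Lemma \ref{select} provides a choice which avoids all $\mathcal E'_\tau$ and all but finitely many $\mathcal E_\tau$. We fix it.

\emph{Step 3: the primitive.} For a simplex $\sigma$ in $M$ and a simplex $\beta$ of $\mathcal B$, let $\sigma*\beta$ be the map on $\sigma\times\operatorname{Cone}(\beta)$ which sends $\{y\}\times\operatorname{Cone}(\beta)$ isometrically onto the cone from $y$ to $\beta$. We orient cones so that $\partial\operatorname{Cone}(\beta)=-\operatorname{Cone}(\partial\beta)$. For $\sigma=[x_0,\ldots,x_j]$ with $j\leq r-1$ put
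\[
c(\sigma)=-\sum_{i=0}^j(-1)^i\,[x_0,\ldots,x_i]*b[x_i,\ldots,x_j].
\]
Since $b$ and the Alexander--Whitney map are chain maps, $\sigma-c(\partial\sigma)=\partial c(\sigma)$. For $j=r$ let $c'(\sigma)$ be the same sum without the term $i=0$. The same computation gives
\[
\sigma-c(\partial\sigma)=\partial c'(\sigma)+[x_0]*b(\partial\sigma).
\]
If $A$ is an apartment and $y$ is a point of its flat, then $[x_0,y]*A$ is a homology between $[x_0]*A$ and this flat.

All these chains map properly to $N$, so Stokes' theorem applies. In both cases we obtain $\int_\sigma\omega=\int_{c(\partial\sigma)}\omega$ for every $d$-simplex $\sigma$. The invariant cochain $\tau\mapsto\int_{c(\tau)}\omega$ vanishes unless $\mathcal E_\tau$ occurs, and so it is the required primitive.
\end{proof}

\begin{teo}\label{harm}
If $H_{n-r}(N;\bbr)\neq0$, then $N$ carries a nonzero harmonic $r$-form which belongs to $L^s$ for all $1<s<\infty$.
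\end{teo}

\begin{proof}
By Proposition \ref{crit} there is a closed compactly supported $r$-form $\omega$ with $R\omega\neq0$. On compactly supported $r$-forms define the symmetric form
\[
Q(\alpha,\beta)=\int_ZR\alpha\cdot\beta^\flat=\int_\ga\langle\pi(\exp H)\alpha^\flat,\beta^\flat\rangle\,dH .
\]
We have $|Q(\alpha,\beta)|\leq\langle T|\alpha|,|\beta|\rangle$. So $Q(\omega,\cdot)=\langle\hat\omega,\cdot\rangle$ for a form $\hat\omega$ with $|\hat\omega|\leq T|\omega|$, and $\hat\omega\in L^s$ by Lemma \ref{gap}.

By Kuga's lemma, $\Delta$ acts on $\beta^\flat$ as minus the Casimir operator of $\gg$, which is symmetric and commutes with $\pi(G)$. Hence
\[
Q(\omega,\Delta\beta)=Q(\Delta\omega,\beta)=Q(d\delta\omega,\beta)=0,
\]
and $\hat\omega$ is harmonic.

Finally, let $\psi\in C_c(Z)$ be nonnegative and positive on the support of $\omega^\flat$, and put $\bar\psi(z)=\int_\ga\psi(z\exp H)\,dH$. Since $R\omega/\bar\psi$ is invariant under $\exp\ga$, Fubini's theorem gives
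\[
Q(\omega,\omega)=\int_{\bar\psi>0}\frac{R\omega}{\bar\psi}\,\omega^\flat\,\bar\psi=\int_{\bar\psi>0}\frac{(R\omega)^2}{\bar\psi}\,\psi>0 .
\]
Thus $\hat\omega\neq0$.
\end{proof}

\section{Zariski dense subgroups}\label{dense}

This section is needed only for Theorems \ref{main2} and \ref{main3}. The group $SL_j(\bbr)$ acts on the space $\bbr^{j\times\ell}$ of matrices by left multiplication. The first lemma is a device from Howe's theory of rank \cite{Ho}, and the second is a form of Herz's majorization.

\begin{lema}\label{howe}
Let $\tau$ be a unitary representation of $SL_{j+2}(\bbr)$, $j\geq2$, without fixed vectors. Its restriction to the middle block $SL_j(\bbr)$ has the form $L^2(\bbr^j)\otimes\tau'$.
\end{lema}

\begin{proof}
The block normalizes the Heisenberg group formed by the first row and the last column. By the Howe--Moore theorem the centre of this group fixes no nonzero vector. By the Stone--von Neumann theorem the Hilbert space is $L^2(\bbr^j)\otimes\mathcal K$, the commutant of the Heisenberg group acts on $\mathcal K$ only, and the linear action $l(g)\otimes1$ of $g\in SL_j(\bbr)$ implements conjugation by $g$. Thus $(l(g)\otimes1)^{-1}\tau(g)=1\otimes\tau'(g)$.
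\end{proof}

For $X\in\bbr^{j\times\ell}$ put $D(X)=\det(X^TX)^{1/2}$, and for $X$ of rank $\ell<j$ let
\[
\varphi(g)=\int_{SO_j}\bigl(D(gkX)/D(X)\bigr)^{-j/2}dk .
\]
This is the spherical function $\varphi_\Theta$ of $SL_j(\bbr)$ for which $\Theta$ is $j/2$ times the $\ell$-th fundamental weight. For the metric $\tr(X^2)$ its Laplace eigenvalue is $j\ell(j-\ell)/4$. The integrand is the square root of the Jacobian of $g$ on the Grassmannian, so $\varphi(g^{-1})=\varphi(g)$. We put
\[
a_t=\diag(e^t,e^t,e^{-t},e^{-t},1,\ldots,1).
\]

\begin{lema}\label{herz}
If $f,f'\in L^2(\bbr^{j\times\ell})\otimes\tau$ are $SO_j$-fixed, then $|\langle gf,f'\rangle|\leq\varphi(g)\|f\|\|f'\|$. If $j>2\ell+2$, then $\varphi(a_t)\leq Ce^{-2\ell t}$ for $t\geq0$.
\end{lema}

\begin{proof}
Regard $f,f'$ as vector-valued functions. For the first claim apply the Cauchy--Schwarz inequality to $\int|f(g^{-1}X)|\,|f'(X)|\,dX$ with the weight $(D(g^{-1}X)/D(X))^{j/2}$ and average over $SO_j$.

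Up to a constant, $\varphi(a_t)$ is the expectation of $D(a_tX)^{-j/2}$ for a Gaussian matrix $X$. Split $X$ into blocks $x,y,z$ of $2$, $2$ and $j-4$ rows. We have $D(a_tX)^2\geq\det(e^{2t}x^Tx+z^Tz)$, and the substitution $x=e^{-t}x'(z^Tz)^{1/2}$ gives
\[
\varphi(a_t)\leq Ce^{-2\ell t}\;\mathbb E\bigl(D(z)^{2-j/2}\bigr)\int_{\bbr^{2\times\ell}}\det(1+x'^Tx')^{-j/4}\,dx' .
\]
The expectation is finite if $j/2-2<j-3-\ell$, and the integral is finite if $j/4>(\ell+1)/2$. Both conditions say $j>2\ell+2$.
\end{proof}

The next proof constructs a finite invariant measure with a product structure. That such measures force rigidity in higher rank is an idea of Fr\k{a}czyk and Lee \cite{FLe}; see also \cite{EFLO}.

\begin{prop}\label{low}
Let $SL_j(\bbr)\to G$ be a nontrivial homomorphism. Assume that the restriction of $\pi$ to $SL_j(\bbr)$ is $L^2(\bbr^{j\times\ell})\otimes\tau$, where $\ell\geq1$, $j>2\ell+2$, and $\tau$ has a nonzero fixed vector. Then $\Gamma$ is not Zariski dense.
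\end{prop}

\begin{proof}
Assume that $\Gamma$ is Zariski dense. The unipotent group $u_s=1+sE_{12}$ commutes with $a_t$.

\emph{Step 1: a limit form.} Let $\mathcal S$ be the Fr\'echet space of $SL_j(\bbr)$-smooth vectors of $\pi$. By the Sobolev inequality on $SO_j$, the $L^2$-norm of $z\mapsto\sup_{k\in SO_j}|f(zk)|$ is a continuous seminorm on $\mathcal S$. So Lemma \ref{herz} shows that the forms $B_t(f,f')=e^{2\ell t}\langle\pi(a_t)f,f'\rangle$, $t\geq0$, are equicontinuous on $\mathcal S$.

Let $\phi,\phi'\in C_c^\infty(\bbr^{j\times\ell})$, and let $v,v'$ be smooth vectors of $\tau$ with fixed components $v_0,v_0'$. A change of variables and the Howe--Moore theorem give
\[
\lim_{t\to\infty}B_t(\phi\otimes v,\phi'\otimes v')=\langle v_0,v'_0\rangle\int\phi(0,y,z)\,\overline{\phi'(x,0,z)}\,dx\,dy\,dz .
\]
An invariant subspace of $\mathcal S$ which is dense in $L^2(Z)$ is dense in $\mathcal S$ (\cite{Po}). This applies to the span of these tensors and to $C_c^\infty(Z)$. Hence $B=\lim B_t$ exists on $\mathcal S$, is nonzero on $C_c^\infty(Z)$, and is $u_s$-invariant in each variable separately.

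\emph{Step 2: an invariant measure.} Choose a positive $f\in\mathcal S$ such that $\log f$ is Lipschitz, for instance a mollification of $\exp(-A\,d(z_0,\cdot))$ with $A$ large. By Step 1 the functions $F_t^\pm(z)=e^{2\ell t}f(za_{\pm t})$ converge to nonzero Radon measures $\nu^\pm$ on $Z$. Moreover $\int_ZF_t^+F_t^-=B_{2t}(f,f)$ is bounded.

Let $P^\pm=LU^\pm$ be the opposite parabolic subgroups of $G$ consisting of those $g$ for which $a_{\mp t}ga_{\pm t}$ is bounded for $t\geq0$. Then $\log F^\pm_t$ is Lipschitz along the $P^\pm$-orbits, uniformly in $t$, and $\nu^\pm$ is quasi-invariant under $P^\pm$. So the lift of $\nu^\pm$ to $G$ determines a nonzero $\Gamma$-invariant measure class $\sigma^\pm$ on $G/P^\pm$.

On $G$ we use local coordinates $(\xi,\eta,l)$, where $\xi=gP^+$, $\eta=gP^-$ and $l\in L$. On a coordinate box $Q$ of diameter $\delta$, the function $F^+_t$ depends only on $\xi$ and $F_t^-$ only on $\eta$, up to factors $e^{O(\delta)}$. Therefore
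\[
\vol(Q)\int_QF_t^+F_t^-=e^{O(\delta)}\int_QF_t^+\int_QF_t^- .
\]
Subdividing into small boxes with $\nu^\pm$-null boundaries, we see that $F_t^+F_t^-$ converges to a finite measure $\mu$ on $Z$, given by limits of Riemann sums with weights $\nu^+(Q)\nu^-(Q)/\vol(Q)$. The same comparison shows that $\mu$ is locally in the class of $\sigma^+\otimes\sigma^-\otimes dl$. The supports of $\sigma^\pm$ are Zariski dense, so they contain an opposite pair. Thus $\mu\neq0$.

Replacing $f$ by $\pi(u_s)f$ does not change $\nu^\pm$, and replacing $f$ by $\pi(a_s)f$ multiplies $\nu^\pm$ by $e^{\mp2\ell s}$. In both cases $\mu$ is unchanged. Hence $\mu$ is invariant under $u_s$ and $a_s$.

\emph{Step 3: the contradiction.} Let $\mathcal H$ be the set of nontrivial closed connected subgroups $S\subset G$ such that $\Gamma\cap S$ is a lattice in $S$ and a unipotent one-parameter subgroup of $S$ acts ergodically on $(\Gamma\cap S)\bs S$. Let $\pm w_S\in\Lambda^{\dim S}\gg$ be the volume element of $S$ for which this lattice has covolume one. We use three facts which hold for every discrete subgroup (\cite{Ra}, \cite[Theorem 3.4]{DM}; see \cite[Sections 2, 3]{MS}):
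\begin{itemize}
\item[(a)] $\mathcal H$ is countable;
\item[(b)] each orbit $\Gamma w_S$ is closed and discrete;
\item[(c)] for $\mu$-almost every $\Gamma g$, the closure of its $u_s$-orbit is $\Gamma\bs\Gamma S(g)g$ with $S(g)\in\mathcal H$.
\end{itemize}

We have $S(ga_t)=S(g)$, and $|g^{-1}w_{S(g)}|$ is a measurable function on $Z$. By Poincar\'e recurrence, almost surely $|a_{-t}g^{-1}w_{S(g)}|$ tends to infinity in neither direction. Thus $g^{-1}w_{S(g)}$ is fixed by $a_t$.

For $S\in\mathcal H$ and $R\in\mathbb N$ consider the number of $w\in\Gamma w_S$ with $|a_{-t}g^{-1}w|\leq R$ for all $t\geq0$. It is finite and does not decrease along the flow $a_t$, so it is invariant almost everywhere. Hence almost every $g$ has the following property: whenever $S\in\mathcal H$ and $a_{-t}g^{-1}w_S$ is bounded for $t\geq0$, it is bounded for all $t$, and so $g^{-1}w_S$ is fixed by $a_t$. The hypothesis here depends only on $gP^+$.

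By the product structure and Fubini's theorem we can now choose $g$ such that $w=g^{-1}w_{S(g)}$ is fixed by $a_t$, and so is $v^{-1}w$ for $\sigma^-$-almost all points $gvP^-$, $v\in U^+$. These $v$ are Zariski dense in $U^+$. As $v^{-1}w-w$ involves only positive weights of $a_t$, it follows that $U^+$ fixes $w$. Then the $\gg$-module generated by $w$ has no positive weights, and it is trivial because $\gg$ is simple. So the Lie algebra of $S(g)$ is a nonzero ideal of $\gg$. This means that $\Gamma$ is a lattice in $G$, a contradiction.
\end{proof}

\begin{teo}\label{biggap}
Let $r\geq9$, let $k$ be a positive integer with $4k<r$, and put $j=r-2k$. If $\Gamma$ is Zariski dense, then
\[
\lambda_0\geq\frac{n\,k\,(j-k)}{2(j+1)} .
\]
\end{teo}

\begin{proof}
The root system is classical. The roots $e_a-e_b$, $a,b\leq r$, give a subalgebra $\mathfrak{sl}_r(\mathbb F)$ of $\gg$ with $\mathbb F\in\{\bbr,\bbc,\mathbb H\}$. So there is a homomorphism $SL_r(\bbr)\to G$ which is compatible with the Cartan decompositions and induces the metric $\tr(X^2)$.

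We claim that for $0\leq\ell\leq k$ the restriction of $\pi$ to $SL_{r-2\ell}(\bbr)$ has the form $L^2(\bbr^{(r-2\ell)\times\ell})\otimes\tau_\ell$. This is trivial for $\ell=0$. If it holds for some $\ell<k$, then $\tau_\ell$ has no fixed vectors, by the Howe--Moore theorem for $\ell=0$ and by Proposition \ref{low} otherwise. Lemma \ref{howe} then gives the claim for $\ell+1$.

Let $f\in C^\infty_c(N)$ be real. Lemma \ref{herz} with $\ell=k$ gives $\langle\pi(g)f,f\rangle\leq\varphi(g)\|f\|^2$ on $SL_j(\bbr)$, with equality at the identity. Comparing second derivatives we get
\[
\sum\|Xf\|^2\geq\tfrac14jk(j-k)\|f\|^2,
\]
where $X$ runs through an orthonormal basis of the traceless symmetric $j\times j$ matrices. The sum has at most $j(j+1)/2$ terms. Each of them equals $\|df\|^2/n$, since $K$ acts irreducibly on $\gp$.
\end{proof}

\section{Groups preserving a totally geodesic submanifold}\label{ex}

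\begin{prop}\label{examples}
We have $i_h(M)\leq i(M)$. For the spaces listed in Theorem \ref{main} we have $i_h(M)\leq r$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a proper complete totally geodesic submanifold. Its transvections generate a closed subgroup of $G$ which is the product of a vector group and a semisimple group. By \cite{Bo} this subgroup has a torsion-free cocompact lattice $\Gamma$. The nearest point projection onto $\Sigma$ is equivariant and does not increase distances. So $\Gamma$ is admissible and $\Gamma\bs M$ is homotopy equivalent to the closed orientable manifold $\Gamma\bs\Sigma$.

For the listed spaces, $\bbr\times SL_r(\bbr)/SO_r$ and $SO^o_{r,r+k-1}/SO_rSO_{r+k-1}$ are totally geodesic submanifolds of codimension $r$ (\cite[Section 5]{BO2}).
\end{proof}

\begin{prop}\label{nondense}
Assume that $\Gamma$ is not Zariski dense and $H_{n-d}(N;\bbr)\neq0$. Then $d\geq i(M)$. If $d=i(M)$, then $\Gamma$ acts cocompactly on a totally geodesic submanifold of codimension $d$.
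\end{prop}

\begin{proof}
If the Zariski closure of $\Gamma$ is reductive, it has a totally geodesic orbit $\Sigma\neq M$ by the Karpelevich--Mostow theorem. Then $H_{n-d}(\Gamma\bs\Sigma;\bbr)\neq0$, and both assertions follow.

Otherwise $\Gamma$ lies in a maximal parabolic subgroup $LU$ by the Borel--Tits theorem. The projection $\bar\gamma\in L$ of $\gamma\in\Gamma$ is a limit of conjugates of $\gamma$. For $\gamma\neq1$ it therefore moves every point by at least the injectivity radius of $N$. Thus $\Gamma\cong\bar\Gamma$, and $\bar\Gamma$ acts freely and properly on the totally geodesic submanifold $F=L\cdot p=\bbr\times B$. Again $d\geq i(M)$, and equality forces $F$ to have codimension $d$ and $\bar\Gamma\bs F$ to be compact.

In this case the elements of $\bar\Gamma$ acting as translations of the factor $\bbr$ form an infinite cyclic normal subgroup (\cite{Eb}). Its generator is $\bar\gamma=\exp(H)k$, where $k\in K\cap L$ and $L$ is the centralizer of $H\in\ga$. Since $\bar\gamma$ or its inverse contracts $U$, we can conjugate $\Gamma$ by an element of $U$ so that $\gamma=\bar\gamma$. By uniqueness of the Jordan decomposition $\Gamma$ then preserves $\{\pm H\}$. As $\Gamma\subset LU$, it centralizes $H$. So $\Gamma=\bar\Gamma$.
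\end{proof}

\section{The classification}\label{class}

For $0\neq x\in\sqrt{-1}\,\gk$ let $\gu(x)\subset\gp_\bbc$ be the sum of the eigenspaces of $\ad(x)$ with positive eigenvalue. Let $V(x)\subset\Lambda^*\gp_\bbc$ be the irreducible $K$-module generated by the top exterior power of $\gu(x)$. We need the following result of Vogan and Zuckerman, which builds on work of Parthasarathy, Kumaresan and Enright (\cite[Sections 3, 4 and 8]{VZ}).

\begin{teo}\label{vz}
If a nontrivial irreducible unitary representation of $G$ with Casimir eigenvalue $0$ shares a $K$-type with $\Lambda^d\gp_\bbc$, then this $K$-type is $V(x)$ for some $x\neq0$ with $\dim\gu(x)\leq d$. Always $\dim\gu(x)\geq r$, and equality can occur only if $\gg$ is isomorphic to
\[
\mathfrak{sl}_{r+1}(\bbr),\quad\mathfrak{so}_{r,q},\quad\mathfrak{su}_{r,q},\quad\mathfrak{sp}_r(\bbr)\quad\text{or}\quad\mathfrak{sl}_{r+1}(\bbc).
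\]
\end{teo}

Assume that $H_{n-r}(N;\bbr)\neq0$. By Kuga's lemma, Theorem \ref{vz} and the direct integral decomposition of $\pi$, the form from Theorem \ref{harm} takes its values in the sum of the $V(x)$ with $\dim\gu(x)=r$. (These occur only once in $\Lambda^r\gp_\bbc$, because the top eigenvalue of $x$ there is simple.) Its components are again harmonic. So we obtain a nonzero harmonic $r$-form $\omega$ with values in a single $V=V(x)$ which lies in all $L^s$, $1<s<\infty$. As $N$ is complete, $d\omega=0$ and $\delta\omega=0$.

The last three families in Theorem \ref{vz} will be excluded by letting $s$ tend to $1$. Comparing refined Kato inequalities with $\lambda_0$ is a familiar method in rank one (\cite{LW}, \cite{Ca}).

\begin{lema}\label{kato}
Assume that $|d|\omega||^2\leq\kappa|\nabla\omega|^2$ with $0<\kappa\leq1$. For $s>1$ the function $w=|\omega|^{s/2}$ lies in $W^{1,2}(N)$ and
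\[
\lambda_0\leq\frac{\|dw\|^2}{\|w\|^2}\leq\frac{s^2\,rE}{4(s-2+1/\kappa)} .
\]
\end{lema}

\begin{proof}
The curvature operator of $M$ is negative semidefinite, so the curvature term in the Weitzenb\"ock formula for $r$-forms is at least $-rE$. For $u=(|\omega|^2+\epsilon)^{1/2}$ this gives
\[
-u\Delta u\geq(1/\kappa-1)|du|^2-rEu^2 .
\]
Multiplying by $\chi^2u^{s-2}$ with a cutoff function $\chi$ and integrating, we get
\[
(s-2+1/\kappa)\int\chi^2u^{s-2}|du|^2\leq rE\int\chi^2u^s+2\int\chi u^{s-1}|d\chi||du| .
\]
Absorb the last term by Young's inequality, let $\epsilon\to0$, and then let $\chi\to1$ with $\sup|d\chi|\to0$. This is possible because $\omega\in L^s$.
\end{proof}

If $\nabla\omega$ takes its values in a submodule of $\gp_\bbc\otimes V$ with orthogonal projection $\Pi$, then $\langle\nabla_X\omega,\omega\rangle=\langle\nabla\omega,\Pi(X\otimes\omega)\rangle$. So we may take
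\begin{equation}\label{kappa}
\kappa=\max\{|\Pi(X\otimes v)|^2\mid X\in\gp,\ v\in V,\ |X|=|v|=1\}.
\end{equation}

\begin{prop}\label{hermitian}
If $\gg=\mathfrak{su}_{r,q}$ with $q\geq\max\{r,3\}$, or $\gg=\mathfrak{sp}_r(\bbr)$ with $r\geq3$, then $H_{n-r}(N;\bbr)=0$.
\end{prop}

\begin{proof}
Otherwise we have $\omega$ and $x$ as above, and $x$ has exactly $r$ nonzero eigenvalues on $\gp^{1,0}$. We claim that they have the same sign.

For $\mathfrak{su}_{r,q}$ the eigenvalues are $x_i-y_a$ with $i\leq r$, $a\leq q$. If all $x_i$ are equal, exactly one $y_a$ differs from them. If not, each $a$ contributes a nonzero eigenvalue. Then $q=r\geq3$ and each $y_a$ agrees with $r-1$ of the $x_i$, so all $y_a$ are equal and exactly one $x_i$ differs from them.

For $\mathfrak{sp}_r(\bbr)$ the eigenvalues are $x_i+x_j$ with $i\leq j$, and we may assume $x_1=\max|x_i|$. For each $j$ the pair $(1,j)$ contributes, unless $x_j=-x_1$, when $(j,j)$ does. This accounts for $r$ pairs. If $x_j=-x_1$ for some $j$ and $l$ is a third index, there is a further pair: $(j,l)$ if $x_l\neq x_1$, and $(l,l)$ otherwise. So the nonzero eigenvalues are the positive numbers $x_1+x_j$. This proves the claim.

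It follows that $\omega$ or $\bar\omega$ has type $(r,0)$ and, being closed, is holomorphic. Thus $\kappa=1/2$ is allowed, and Lemma \ref{kato} with $s\to1$ gives $\lambda_0\leq rE/4$. On the other hand, Lemma \ref{gap} applies to the roots $2e_i$, with $\Theta=e_1+\ldots+e_r$. The values are as follows.
\[
\begin{array}{c|c|c|c|c}
\gg&\text{multiplicities of }e_i\pm e_j,\ e_i,\ 2e_i&E&rE/4&\langle\Theta,2\rho-\Theta\rangle\\ \hline
\mathfrak{su}_{r,q}&2,\ 2(q-r),\ 1&2(r+q)&r(r+q)/2&r(2q-1)\\
\mathfrak{sp}_r(\bbr)&1,\ 0,\ 1&2(r+1)&r(r+1)/2&r^2
\end{array}
\]
In both rows the lower bound exceeds the upper bound.
\end{proof}

\begin{prop}\label{slc}
If $\gg=\mathfrak{sl}_m(\bbc)$ with $m=r+1\geq3$, then $H_{n-r}(N;\bbr)=0$.
\end{prop}

\begin{proof}
Otherwise we have $\omega$ and $x$ as above. As an $SU_m$-module $\gp_\bbc$ is $\mathfrak{sl}_m(\bbc)$, and $\gu(x)$ is the nilradical of a parabolic subalgebra. It has dimension $m-1$. Conjugating $\omega$ if necessary, we can assume that $V=S^m\bbc^m$, with highest weight vector $e=E_{12}\wedge\ldots\wedge E_{1m}$.

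By Pieri's rule $\gp_\bbc\otimes V$ has four inequivalent components, with highest weights
\[
(m+1,0,\ldots,0,-1),\quad(m,0,\ldots,0),\quad(m,1,0,\ldots,0,-1),\quad(m-1,1,0,\ldots,0).
\]
The last three are not killed by both exterior multiplication and contraction, because the images of these maps contain the highest weight vectors
\[
\diag(m-1,-1,\ldots,-1)\wedge e,\qquad E_{2m}\wedge e,\qquad E_{13}\wedge\ldots\wedge E_{1m}.
\]
Since $d\omega=0$ and $\delta\omega=0$, the values of $\nabla\omega$ lie in the first component.

To compute \eqref{kappa}, realize $S^m\bbc^m$ as polynomials in $z_1,\ldots,z_m$, with $\partial_j$ adjoint to $z_j$. We can assume that $X=\diag(x_j)$ is real, with $\sum x_j=0$ and $\sum x_j^2=1$. Different weights being orthogonal, we can also assume that $v$ is a unit multiple of a monomial $z^\nu$.

The projection of $X\otimes v$ to $S^{m+1}\bbc^m\otimes(\bbc^m)^*$ corresponds isometrically to the tuple $(m+1)^{-1/2}(x_jz_jv)_j$. In this space the first component is the orthogonal complement of the tuples $(z_jv')_j$, $v'\in V$, and such a tuple has squared norm $2m|v'|^2$. With $y=\frac1m\sum\nu_jx_j$ we obtain
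\[
(m+1)|\Pi(X\otimes v)|^2=\sum_j(\nu_j+1)x_j^2-\frac m2y^2 .
\]
Let $a=\max x_j$ and $-b=\min x_j$. Then $x_j^2\leq ab+(a-b)x_j$, so the right-hand side is at most
\[
1+m\Bigl(ab+(a-b)y-\frac{y^2}2\Bigr)\leq1+\frac m2(a^2+b^2)\leq1+\frac m2 .
\]
Hence we can take $\kappa=(m+2)/(2m+2)$. As $E=2m$, Lemma \ref{kato} with $s\to1$ gives $\lambda_0\leq(m-1)(m+2)/2$.

Lemma \ref{gap} with $\Theta=\sum_{i\leq m/2}(e_i-e_{m+1-i})$ and $\rho=\sum(m+1-2i)e_i$ gives $\lambda_0\geq m(m-1)$. For $m\geq3$ this is a contradiction.
\end{proof}

We can now prove Theorem \ref{main}. Propositions \ref{crit} and \ref{examples} give $r\leq i_h(M)\leq i(M)$, and $i_h(M)=r$ for the listed spaces. Conversely, if $i_h(M)=r$, then $\gg$ belongs to one of the five families in Theorem \ref{vz}. Since $\mathfrak{su}_{2,2}\cong\mathfrak{so}_{2,4}$ and $\mathfrak{sp}_2(\bbr)\cong\mathfrak{so}_{2,3}$, Propositions \ref{hermitian} and \ref{slc} leave only the first two. \qed

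\section{Further applications}\label{appl}

The following lemma uses a variant of the natural flow of \cite{CMW1}.

\begin{lema}\label{flow}
If the root system is classical, $d<n$ and $3dE<\lambda_0$, then $H_{n-d}(N;\bbr)=0$.
\end{lema}

\begin{proof}
Choose $s>1$ and $\lambda$ with $3sdE<\lambda<\lambda_0$. The function $F(\exp(X)p)=s\log\det(\cosh(\ad X)|_\gp)$ on $M$ is smooth and $K$-invariant. On $\ga$ it equals $s\sum m_\alpha\log\cosh\alpha$, so $e^{-F}$ is integrable and $|dF|$ is bounded.

We claim that $\nabla^2F\leq3sE$. Along $\ga$ the Hessian is at most $sE$ by \eqref{einstein}. At a regular $H$ its other eigenvalues are $\beta(\nabla F)\coth\beta(H)$, $\beta\in\Psi^+$. Since $\beta(\nabla F)$ vanishes on the wall of $\beta$, it is at most $sE\beta(H)$. It is also at most $s\sum m_\alpha|\langle\alpha,\beta\rangle|\leq2sE$. Indeed, the integers $|\langle\alpha,\beta\rangle|$ are at most their squares, so this follows from \eqref{einstein} if $|\beta|^2\leq2$, and the case $\beta=2e_i$ follows from the same estimate for $e_i$. Now $\coth t\leq1+1/t$ gives the claim.

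Let $f\in C_c^\infty(N)$ be nonnegative and nonzero, and let $\phi$ be the convolution of $(\Delta-\lambda)^{-1}f$ with $e^{-F}$. Then $\phi$ is smooth and positive, $|d\log\phi|$ is bounded, $\Delta\phi\geq\lambda\phi$ and $\nabla^2\phi\geq-3sE\phi$. For every tangent subspace $W$ of codimension $d$ we get
\[
\tr_W\nabla^2\log\phi\leq\phi^{-1}\bigl(-\Delta\phi-\tr_{W^\perp}\nabla^2\phi\bigr)\leq-\lambda+3sdE<0 .
\]
So the gradient flow of $\log\phi$ makes the volume of any integral $(n-d)$-cycle arbitrarily small. As $N$ has bounded geometry, the cycle bounds by the Federer--Fleming deformation theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\Gamma$ be Zariski dense. Theorem \ref{biggap} with $k=\lfloor r/5\rfloor$ gives
\[
\lambda_0\geq n\cdot\frac{r-4}5\cdot\frac r{3r+5}\geq\frac{nr}{16}.
\]
The roots $2e_i$ have multiplicity at most $3$, and $n\geq r^2/2$. So \eqref{einstein} gives $rE\leq2n+4r\leq2.02\,n$. For $d\leq r^2/100$ we get $3dE\leq0.0606\,nr<\lambda_0$, and Lemma \ref{flow} proves (i).

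The reflective submanifolds tabulated in \cite[Section 7]{BO2} show that $i(M)\leq4r\leq r^2/100$. Hence a group with homology in codimension $d\leq i(M)$ is not Zariski dense. Propositions \ref{examples} and \ref{nondense} give the remaining assertions.
\end{proof}

For real Grassmannians we need a sharper spectral bound than Lemma \ref{gap}.

\begin{lema}\label{sogap}
For $\gg=\mathfrak{so}_{r,q}$ we have $\lambda_0\geq r(q-2)$.
\end{lema}

\begin{proof}
Here $E=r+q-2$. Let $X_{ia}=E_{ia}+E_{ai}$, $i\leq r<a$, be the standard orthonormal basis of $\gp$. For real $f\in C_c^\infty(N)$ put
\[
I=\sum\int_Z(X_{jb}X_{ia}f)(X_{ja}X_{ib}f),\qquad J=\sum\int_Z(X_{ja}X_{ia}f)(X_{jb}X_{ib}f),
\]
with summation over all indices. The Cauchy--Schwarz inequality and Bochner's formula give
\[
I\leq\|\nabla^2f\|^2=\|\Delta f\|^2+E\|df\|^2,\qquad J=\sum_{i,j}\Bigl\|\sum_aX_{ja}X_{ia}f\Bigr\|^2\geq\frac1r\|\Delta f\|^2 .
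\]
For $a\neq b$ we have $[X_{ja},X_{jb}]X_{ia}f=-X_{ib}f$, because $f$ is $K$-invariant. Integration by parts therefore gives $I-J=r(q-1)\|df\|^2$. Together these imply $\|\Delta f\|^2\geq r(q-2)\|df\|^2$. So the spectrum misses the interval $(0,r(q-2))$, and $\lambda_0>0$ by Lemma \ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Proposition \ref{nondense} it suffices to show that $\Gamma$ is not Zariski dense. Let $\omega$ and $x$ be as in Section \ref{class}.

First let $r\geq32$. Lemma \ref{kato} with $\kappa=1$ and $s=2$ gives $\lambda_0\leq rE$, and $rE<2n$ by \eqref{einstein}, as there are no roots $2e_i$. For Zariski dense $\Gamma$, Theorem \ref{biggap} with $k=6$ and $j\geq20$ would give $\lambda_0\geq3n(j-6)/(j+1)\geq2n$.

Now let $\gg=\mathfrak{so}_{r,q}$ with $q\geq r+3$. On $\gp_\bbc=\bbc^r\otimes\bbc^q$ the element $x$ has eigenvalues $x_i+y_a$, where both lists are symmetric about $0$. Exactly $2r$ of them are nonzero. If some $x_i\neq0$, each $a$ contributes at least one of them, and at least two if $r\geq3$. This is too many. So all $x_i$ vanish and $\gu(x)=\bbc^r\otimes v_1$ with $v_1$ isotropic. Thus $V$ is the module of traceless symmetric $r$-tensors on $\bbc^q$.

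The components of $\bbc^q\otimes V$ have highest weights $(r+1)$, $(r,1)$ and $(r-1)$. Let $v_2$ be the next weight vector of $\bbc^q$ and let $0\neq y\in\bbc^r$. Multiplying the generator of $\Lambda^r\gu(x)$ by $y\otimes v_2$, or contracting it with $y\otimes\bar v_1$, produces nonzero $SO_q$-highest weight vectors of the last two weights. As before it follows that $\nabla\omega$ has values in the tensor product of $\bbc^r$ with the first component. For the projection onto that component the constant \eqref{kappa} is $\kappa=(r+q-2)/(2r+q-2)$ (\cite{SW}, \cite{CGH}).

Take $s=2(q-2)/(r+q-2)$, which is greater than $1$. Then $s-2+1/\kappa=s/2$, and the upper bound in Lemma \ref{kato} equals $r(q-2)$. By Lemma \ref{sogap} the function $w$ minimizes the Rayleigh quotient, so it is a positive square integrable eigenfunction of $\Delta$. Edwards, Fr\k{a}czyk, Lee and Oh \cite{EFLO} proved that no such function exists for a Zariski dense discrete subgroup of infinite covolume in a simple group of higher rank.
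\end{proof}

Theorem \ref{main3} leaves finitely many spaces undecided, among them $SL_3(\bbr)/SO_3$. We also have not determined $i_h(M)$ for all $M$. Our results suggest the following.

\smallskip
{\sc Conjecture.} The equality $i_h(M)=i(M)$ holds whenever $\rk(M)\geq2$.
\smallskip

We have proved this for $\rk(M)\geq400$. By Theorem \ref{main} it also holds if $i(M)\leq\rk(M)+1$, which covers the two listed families as well as $SL_3(\bbc)/SU_3$, $G_2^2/SO_4$ and $Sp_3(\bbr)/U_3$.

\end{document}
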